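\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}
\title[Sharp Weyl law for BV potentials and coefficients]{Weyl's law with sharp remainder for potentials and coefficients of bounded variation}
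\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the negative eigenvalues of $-h^2\Delta+V$ on $\R^n$, $n\ge3$, and prove that their number differs from the Weyl term by at most $Ch^{1-n}$ times the total variation of $|V|^{(n-3)/2}V$. The constant depends only on the dimension, $h>0$ is arbitrary, and $V$ may be discontinuous and unbounded. In every dimension, we also obtain the sharp remainder $O(\lambda^{n-1})$ for divergence form operators whose coefficients have bounded variation (BV). The proofs rest on a nontrapping resolvent estimate, which holds once the variation of the coefficients is used as an absorbing potential.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{s:intro}

This paper gives a Weyl law with optimal remainder for the Schr\"odinger operator
\begin{equation}\label{e:P}
-h^2\Delta+V(x) \quad\text{on } L^2(\R^n),\qquad n\ge3,\quad h>0,
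\end{equation}
with a potential that may be discontinuous and unbounded. We take $V$ real valued, write $V_\pm:=\max(\pm V,0)$, and suppose
\begin{equation}\label{e:V}
V\in L^1_{\rm loc}(\R^n),\qquad V_-\in L^{n/2}(\R^n).
\end{equation}
Then \eqref{e:P} is defined by its quadratic form and has a finite number $N(h)$ of negative eigenvalues, counted with multiplicity. Our only regularity assumption is that
\begin{equation}\label{e:Phi}
\Phi:=|V|^{(n-3)/2}\,V
\end{equation}
has locally bounded variation, so that $\nabla\Phi$ is a measure. In dimension three, $\Phi$ is $V$ itself.

The size of $V_+$ matters only near the classically allowed region. Accordingly, let $\mathcal U$ be the union of all open cubes that have more than half of their volume in $\{V<0\}$, and put
\begin{equation}\label{e:var}
\V:=|\nabla\Phi_-|(\R^n)+|\nabla\Phi_+|(\mathcal U)\ \le\ |\nabla\Phi|(\R^n).
\end{equation}
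If $\{V<0\}$ is bounded, so is $\mathcal U$. Let $c_n$ be $(2\pi)^{-n}$ times the volume of the unit ball.

\begin{theorem}\label{t:main}
For each $n\ge3$ there is a constant $C$, depending only on $n$, with the following property. If $V$ obeys \eqref{e:V} and $\Phi$ has locally bounded variation, then
\begin{equation}\label{e:main}
\Big|N(h)-c_nh^{-n}\int_{\R^n}V_-^{n/2}\,dx\Big|\le C\,h^{1-n}\,\V,\qquad h>0.
\end{equation}
\end{theorem}

In particular, the remainder is $O(h^{1-n})$ whenever $V$ is locally bounded, is locally BV, and is nonnegative outside a compact set. No noncritical condition is needed. For a well $V=1-2\cdot\one_S$, with $S$ any set of finite measure, the remainder is at most $Ch^{1-n}\Per(S)$. The theorem also covers $V=1-|x|^{-s}$ for all $0<s<2$. The harmonic oscillator shows that the power of $h$ cannot be improved, and scaling then dictates the exponent in \eqref{e:Phi}.

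Theorem \ref{t:main} addresses a question of Mikkelsen \cite{mi}, who asks how little smoothness the remainder $O(h^{1-n})$ requires, and whether \eqref{e:V} alone might suffice. Frank \cite{fr} shows that \eqref{e:V} gives the leading term. For smooth $V$, the sharp remainder is due to Helffer and Robert \cite{hr}, following H\"ormander \cite{ho}. Zielinski and Ivrii obtained it for coefficients with H\"older continuous first derivatives (see \cite{zi} and the account in \cite{mi}), and Bronstein and Ivrii \cite{bi,iv} for first derivatives with a logarithmic modulus of continuity. For \eqref{e:P}, Mikkelsen proves it when $V\in C^{1,1/2}$, and gets $O(h^{2/3-n})$ when $V$ is Lipschitz. These sharp results all need a continuous gradient, while Theorem \ref{t:main} needs only a measure. On the scale of the spaces $W^{s,1}$ this is the threshold. In Appendix \ref{a:example} we give a bounded $V$, with $V-1$ compactly supported and in $W^{s,1}$ for every $s<1$, for which the remainder is not $O(h^{1-n})$.

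We derive Theorem \ref{t:main} from an estimate for the acoustic eigenvalue problem
\begin{equation}\label{e:acoustic}
-\dive(A(x)\nabla u)=\nu\,\beta(x)u\quad\text{in a bounded open set }\Omega\subseteq\R^n,\qquad n\ge1.
\end{equation}
Here $A$ is a real symmetric matrix, $A$ and $\beta$ are measurable, and for some $\Lambda\ge1$,
\begin{equation}\label{e:ell}
\Lambda^{-1}I\le A\le\Lambda I,\qquad\Lambda^{-1}\le\beta\le\Lambda .
\end{equation}
Let $N_D(\lambda)$ and $N_N(\lambda)$ count the Dirichlet and Neumann eigenvalues $\nu<\lambda^2$, and put
\begin{gather*}
\W(\lambda):=c_n\lambda^n\int_\Omega\beta^{n/2}(\det A)^{-1/2}dx,\qquad \Omega_r:=\{x\in\Omega:\dist(x,\partial\Omega)<r\},\\
\omega(r):=\sup_{|y|<r}\int_{\Omega\setminus\Omega_r}\big(|A(x+y)-A(x)|+|\beta(x+y)-\beta(x)|\big)dx .
\end{gather*}

\begin{theorem}\label{t:acoustic}
Assume \eqref{e:ell}. There is $C$, depending only on $n$ and $\Lambda$, so that
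\begin{equation}\label{e:acoustic est}
|N_D(\lambda)-\W(\lambda)|\le C\lambda^n\big(\omega(1/\lambda)+|\Omega_{1/\lambda}|\big),\qquad\lambda>0 .
\end{equation}
If $A$ and $\beta$ have bounded variation and $\Omega$ has Lipschitz boundary, then both $N_D(\lambda)$ and $N_N(\lambda)$ equal $\W(\lambda)+O(\lambda^{n-1})$ as $\lambda\to\infty$.
\end{theorem}

Thus the sharp remainder holds for composite media whose interfaces are arbitrary boundaries of sets of finite perimeter. They may have corners, cross one another, or accumulate. For smooth coefficients and boundaries the sharp remainder is Seeley's \cite{se}, and for smooth interfaces see Safarov \cite{sa}. On rough geometry, the bracketing method that goes back to Courant \cite{co} loses a factor $\log\lambda$; see \cite{la,ns}. Frank and Larson \cite{fl} obtain sharp results for Riesz means of positive order for the Laplacian on Lipschitz domains.

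Our starting point is the one dimensional resolvent estimate of Datchev and Shapiro \cite[Theorem 3.2]{ds}, which they use to prove wave decay. They multiply the pointwise energy of a solution by a weight $e^q$, where the measure $dq$ dominates the unfavorable part of the variation of the coefficients. The product is then monotone, up to source terms, even across jumps. For $n\ge2$ their estimate is false, because a jump can trap waves by total internal reflection. But the effect of the weight is to damp a wave at the rate $dq$ as it travels, and this makes sense in any dimension. We therefore add to the operator an absorbing term $-i\gamma$, where $\gamma$ is a smoothed copy of the variation measure. With this term the energy argument goes through, and removing the term again changes the eigenvalue count by only $O(\int\gamma)$.

Section \ref{s:review} collects standard facts. In Section \ref{s:resolvent} we prove the resolvent estimate, Theorem \ref{t:resolvent}, for a smooth model operator. In Section \ref{s:model} we count the eigenvalues of the model. The main new step there is a convexity argument, Lemma \ref{l:square}, which sums the contributions of all time scales without a logarithmic loss. We prove Theorem \ref{t:acoustic} in Section \ref{s:acoustic} and Theorem \ref{t:main} in Section \ref{s:schrodinger}.

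Several other ingredients have familiar sources. The multiplier in Section \ref{s:resolvent} is of Morawetz type \cite{mo}. Comparing an operator with a trace class modification through a determinant is standard in the theory of resonances \cite{sj}. Framing a rough operator between smooth ones is the method of \cite{zi,bi}, and cubes adapted to the local wavelength appear in \cite{fe}.

We do not obtain a second term in the asymptotics, nor a two dimensional version of Theorem \ref{t:main}. As stated, \eqref{e:main} fails for $n=2$, since then every nonzero $V\le0$ has a bound state for all $h$.

\section{Review of BV and semiclassical calculus}\label{s:review}

We write $\|\cdot\|$ for $L^2$ and operator norms, and $\|\cdot\|_2$, $\|\cdot\|_1$ for the Hilbert--Schmidt and trace norms. The \emph{index} of a quadratic form is the largest dimension of a subspace on which it is negative definite, and $N(H)$ is the index of the form of $H$. If $\chi_i$ are real Lipschitz functions with $\sum\chi_i^2=1$, then
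\begin{equation}\label{e:ims}
A\nabla u\cdot\nabla\bar u=\sum_iA\nabla(\chi_iu)\cdot\nabla(\chi_i\bar u)-|u|^2\sum_iA\nabla\chi_i\cdot\nabla\chi_i .
\end{equation}
For $n\ge3$ and $W\ge0$, the Cwikel--Lieb--Rozenblum inequality \cite{flw} says that
\begin{equation}\label{e:clr}
N(-\Delta-W)\le C\int W^{n/2}.
\end{equation}

Let $f$ have locally bounded variation. We use the following from \cite[Chapter 3]{afp}. If $\varphi$ is Lipschitz, then $|\nabla(\varphi\circ f)|\le\operatorname{Lip}(\varphi)|\nabla f|$. The coarea formula reads $|\nabla f|(\R^n)=\int\Per(\{f>t\})dt$. For $|y|<r$,
\begin{equation}\label{e:translate}
\int_{\Omega\setminus\Omega_r}|f(x+y)-f(x)|dx\le r|\nabla f|(\Omega).
\end{equation}
If $Q$ is an open cube of side $r$, or the open box formed by two adjacent such cubes, and $f$ vanishes on at least a quarter of $Q$, then
\begin{equation}\label{e:poincare}
\int_Q|f|\le Cr|\nabla f|(Q).
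\end{equation}
These facts let us cut $\R^n$ into regions where the local wavenumber is nearly constant. We defer the proof to Appendix \ref{a:cubes}.

\begin{proposition}[dyadic decomposition]\label{p:cubes}
Let $V$ be as in Theorem \ref{t:main}, with $\V<\infty$. Put $k:=V_-^{1/2}$ and let $\delta>0$. There are disjoint bounded open sets $G_j$, $j\in\Z$, all but finitely many of them empty, with the following properties. Up to a null set, $G_j$ is a union of dyadic cubes $Q$ of side $2^{-j}$, each satisfying
\begin{equation}\label{e:clean}
2^{j(n-2)}\int_QV_+\le1,\qquad\int_{Q\cap\{k>2^{j+2}\}}k^n\le\delta .
\end{equation}
Moreover $\int_{\R^n\setminus\bigcup G_j}k^n+\sum_j\sigma_j\le C(n,\delta)\V$, where
\begin{equation}\label{e:sigma}
\sigma_j:=2^{jn}|(G_j)_{2^{1-j}}|+2^{jn}|G_j\cap\{k<2^j\}|+\int_{G_j\cap\{k>2^{j+2}\}}k^n+2^{j(n-2)}\int_{G_j}V_+ .
\end{equation}
\end{proposition}

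Next we recall the Weyl calculus from \cite[Chapters 7 and 9]{dsj} and \cite[Chapter 4]{zw}. An order function is a function $m>0$ on $\R^{2n}$ with $m(X)\le C\langle X-Y\rangle^Nm(Y)$. The class $S(m)$ consists of the symbols $b$ with $|\partial^\alpha b|\le C_\alpha m$ for all $\alpha$. Let $\Psi(m)$ be the class of their quantizations $b^w=b^w(x,hD)$, where $D=-i\nabla$ and $0<h\le1$. Operators in $\Psi(1)$ are bounded on $L^2$, and $\Psi(m_1)\Psi(m_2)\subseteq\Psi(m_1m_2)$. If $m$ is integrable and $b\in S(m)$, then
\[
\|b^w\|_1\le Ch^{-n}\int m,\qquad\tr b^w=(2\pi h)^{-n}\int b .
\]
The symbol of $b^wc^w$ has the usual expansion in powers of $h$. By Taylor's formula, the remainder after $r$ terms lies in $h^rS(m)$ provided that, whenever $|\alpha|+|\alpha'|=r$, we have $\partial_x^\alpha\partial_\xi^{\alpha'}b\in S(m_1)$ and $\partial_\xi^\alpha\partial_x^{\alpha'}c\in S(m_2)$ for some $m_1,m_2$ with $m_1m_2\le m$. All these bounds involve finitely many seminorms, and depend on the order functions only through the constants $C$ and $N$.

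Finally, put
\[
\kappa_jY:=\partial_t\big(e^{-itx_j/h}Ye^{itx_j/h}\big)\big|_{t=0}=\tfrac ih[Y,x_j].
\]
This is a derivation which commutes with adjoints, and $\kappa_j(b^w)=(\partial_{\xi_j}b)^w$. If the derivative exists in trace norm, as it does in every application below, then
\begin{equation}\label{e:trkappa}
\tr\kappa_jY=0 .
\end{equation}

\section{Weighted resolvent estimate}\label{s:resolvent}

In this section we introduce the model operator and show that absorption makes it nontrapping. Fix $K>0$ and a smooth $\theta:\R^n\to(0,1]$, equal to $1$ for $|\xi|\le K$ and to $|\xi|^{-n-1}$ for large $|\xi|$. Let $\gamma:\R^n\to(0,1]$ be smooth and integrable, with
\begin{equation}\label{e:gamma}
|\partial^\alpha\gamma|\le C_\alpha\gamma,\qquad\gamma(x)\le C_0\langle x-y\rangle^{n+1}\gamma(y).
\end{equation}
Put
\[
\mu(x,\xi):=\gamma(x)\theta(\xi)^2,\qquad g:=\gamma^{1/2}\theta(hD),\qquad M:=h^{-n-1}\int\gamma .
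\]
The letter $B$ will stand for an operator in $\Psi(1)$, and $E$ for one in $\Psi(\mu)$. Both may change at each occurrence, even within a formula. Since $g^{\pm1}\in\Psi(\mu^{\pm1/2})$, we have
\begin{equation}\label{e:rules}
E=g^*Bg,\qquad\|E\|_1\le CM,\qquad[g,B]=hBg,\qquad\kappa_jg=Bg .
\end{equation}
Call a symbol $b$ \emph{slow} if $b\in S(1)$ and $\partial_xb\in S(\mu)$. Symbols in $S(\mu)$ are slow. If $b$ and $c$ are slow, then
\begin{equation}\label{e:slow}
b^wc^w=(bc)^w+hE,\qquad[b^w,c^w]=hE .
\end{equation}

Let $p$ be a real slow symbol such that $p-1$ has compact support in $\{|\xi|<K\}$ and, for some $c_0\in(0,1]$,
\begin{equation}\label{e:nondeg}
|p|+|\partial_\xi p|+\gamma\ge c_0\quad\text{on }\R^{2n}.
\end{equation}
Let $E_0\in\Psi(\mu)$ be self-adjoint. The model operator and its absorbing version are
\begin{equation}\label{e:model}
H:=p^w+E_0,\qquad L:=H-ig^*g .
\end{equation}
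Write $z=s+i\eta$ with $\eta>0$, and $R=R(z):=(L-z)^{-1}$. Both $L$ and $L_j:=\kappa_jL$ have slow symbols. With $\ell:=p-i\mu$, we have $L=\ell^w+E$.

In Sections \ref{s:resolvent} and \ref{s:model}, constants depend only on $n$, $K$, $c_0$, the constants in \eqref{e:gamma}, and finitely many seminorms of $p\in S(1)$, $\partial_xp\in S(\mu)$ and $E_0\in\Psi(\mu)$. They do not depend on $h$, on the size of $\supp(p-1)$, or otherwise on $\gamma$.

We use \eqref{e:nondeg} as follows. Let $\chi\in[0,1]$ be a smooth function of $|\partial_\xi p|^2$, equal to $0$ where $|\partial_\xi p|\le c_0/4$ and to $1$ where $|\partial_\xi p|\ge c_0/2$. On $\supp\chi$ we have $\mu=\gamma$, and on $\supp(1-\chi)$ we have $|\ell|\ge c_0/4$. Put $\eta_0:=c_0/16$. For $|z|<2\eta_0$, the symbols
\[
a:=\chi\,\partial_\xi p/|\partial_\xi p|^2,\qquad e_z:=(1-\chi)/(\ell-z)
\]
are slow, $a$ is real and compactly supported, $e_z$ is holomorphic in $z$, and
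\begin{equation}\label{e:unity}
1=a\cdot\partial_\xi\ell+e_z(\ell-z).
\end{equation}
By \eqref{e:slow}, for every slow $b$,
\begin{equation}\label{e:quantized}
b^w=\sum_j(ba_j)^wL_j+(be_z)^w(L-z)+E .
\end{equation}

\begin{theorem}\label{t:resolvent}
There exist $C,h_0>0$ so that, for $h\le h_0$, $|z|\le\eta_0$, $\imag z>0$ and $y\in\R^n$,
\begin{equation}\label{e:resolvent}
\big\|\langle x-y\rangle^{-1}R(z)\langle x-y\rangle^{-1}\big\|\le Ch^{-1}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\rho:=\langle x-y\rangle^{-1}$ and $u:=R\rho f$, with $f\in L^2$. The imaginary part of $\langle u,(L-z)u\rangle$ gives
\begin{equation}\label{e:dissipation}
\eta\|u\|^2+\|gu\|^2\le\|f\|\|\rho u\|.
\end{equation}
This controls every error term caused by the variation of $p$ in $x$.

Let $\phi:=2\langle x-y\rangle-\log\langle x-y\rangle$. Its first derivatives lie in $S(1)$ and its third derivatives in $S(\rho^2)$. With $\zeta:=\nabla\langle x-y\rangle$, its Hessian is
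\[
(2-\rho)\rho\,(I-\zeta\otimes\zeta)+\rho^2\zeta\otimes\zeta\ge\rho^2I .
\]
Put $v_j:=(\partial_{\xi_j}p)^w$ and $X:=\sum_j(\partial_j\phi)v_j$. Since $[p^w,v_j]=hE$, expanding $[p^w,\partial_j\phi]$ to second order yields
\[
\tfrac ih[p^w,X]=\sum_{j,l}v_l(\partial_l\partial_j\phi)v_j+h\rho B\rho+E .
\]
Therefore
\[
\sum_j\|\rho v_ju\|^2\le h^{-1}|\langle u,[p^w,X]u\rangle|+Ch\|\rho u\|^2+C\|gu\|^2 .
\]
In the commutator we may replace $p^w$ by $p^w-s$, and $(p^w-s)u=\rho f+i\eta u+Eu$. Because $X\in\Psi(1)$, it follows that
\[
|\langle u,[p^w,X]u\rangle|\le C\big(\|f\|\|\rho u\|+\eta\|u\|^2+\|gu\|^2\big)\le C\|f\|\|\rho u\|.
\]
Next, \eqref{e:quantized} with $b=1$ gives $u=\sum a_j^wv_ju+e_z^w\rho f+Eu$. Hence
\[
\|\rho u\|^2\le C\sum_j\|\rho v_ju\|^2+C\|f\|^2+C\|gu\|^2\le Ch^{-1}\|f\|\|\rho u\|+C\|f\|^2+Ch\|\rho u\|^2 .
\]
For small $h$ the last term is absorbed, and $\|\rho u\|\le Ch^{-1}\|f\|$.
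\end{proof}

We will use Theorem \ref{t:resolvent} through the trace class operators
\[
T=T(z):=gR(z)g^*,\qquad T':=\partial_zT=gR^2g^* .
\]
The resolvent identity gives
\begin{equation}\label{e:optical}
\imag T=T^*T+\eta\,gR^*Rg^*=TT^*+\eta\,gRR^*g^* .
\end{equation}
In particular $\|T\|\le1$ whenever $\eta>0$.

\begin{corollary}\label{c:trace}
For $h\le h_0$, $|z|\le\eta_0$, $\eta>0$ and $E\in\Psi(\mu)$,
\begin{equation}\label{e:trace bounds}
|\tr(ER)|+|\tr T|+\|T\|_2^2+\eta\|T'\|_1\le CM .
\end{equation}
\end{corollary}

\begin{proof}
Let $\chi_y$, $y\in\Z^n$, be the translates of a real function in $C_0^\infty(\R^n)$, with $\sum\chi_y^2=1$. Put $\rho_y:=\langle x-y\rangle^{-1}$. By \eqref{e:gamma}, $\chi_yE\rho_y^{-1}\in\gamma(y)\Psi(\theta^2\rho_y^{n+1})$, so its trace norm is at most $Ch^{-n}\gamma(y)$. Thus
\[
|\tr(ER)|\le\sum_y\|\chi_yE\rho_y^{-1}\|_1\|\rho_yR\chi_y\|\le Ch^{-n-1}\sum_y\gamma(y)\le CM .
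\]
The choice $E=g^*g$ bounds $\tr T$. Taking traces in \eqref{e:optical} then bounds $\|T\|_2^2$, $\eta\|Rg^*\|_2^2$ and $\eta\|gR\|_2^2$. Finally, $\|T'\|_1\le\|gR\|_2\|Rg^*\|_2$.
\end{proof}

\section{Eigenvalue count for the model operator}\label{s:model}

We keep the assumptions of Section \ref{s:resolvent}, and prove the following.

\begin{theorem}\label{t:model}
There exist $C,h_0>0$ so that
\begin{equation}\label{e:model count}
\big|N(H)-(2\pi h)^{-n}\vol\{p<0\}\big|\le CM,\qquad 0<h\le h_0 .
\end{equation}
\end{theorem}

We will integrate the trace of the resolvent along the imaginary axis. Corollary \ref{c:trace} gives $\eta\|T'\|_2\le CM^{1/2}$ by Cauchy's estimate, which just fails to make $\eta\|T'\|_2^2$ integrable at $\eta=0$. Lemma \ref{l:square} closes this gap, and Lemma \ref{l:symbol} uses it to replace $R$ by the symbol $(\ell-z)^{-1}$.

Both lemmas come from one identity. We have $\kappa_jR=-RL_jR$, and $RY=(Y+R[Y,L])R$ for any bounded $Y$. Multiplying \eqref{e:quantized} by $R$ on both sides and using \eqref{e:slow}, we get, for slow $b$ and $|z|<2\eta_0$,
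\begin{equation}\label{e:master}
Rb^wR=-\sum_j\big((ba_j)^w+hRE\big)\kappa_jR+R(be_z)^w+RER .
\end{equation}
If $b$ is holomorphic in $z$, so are the operators $E$ here.

\begin{lemma}\label{l:square}
For small $h$, we have $\displaystyle\int_0^{\eta_0}\eta\,\|T'(i\eta)\|_2^2\,d\eta\le CM$.
\end{lemma}

\begin{proof}
Put $J(z):=\|T(z)\|_2^2$. Since $T$ is holomorphic,
\begin{equation}\label{e:laplace}
\partial_s^2J+\partial_\eta^2J=4\|T'\|_2^2 .
\end{equation}
We will show that $\partial_s^2J$ accounts for at most half of the right side, up to an error $O(M)$.

By \eqref{e:rules}, $g(\kappa_jR)g^*=\kappa_jT+BT+TB$. Also $\kappa_jR=-(L_j+hRE)R^2$, so $g(\kappa_jR)g^*=(B+hTB)T'$. As $\|T\|\le1$, these give
\begin{equation}\label{e:kappaT}
\|\kappa_jT\|_2\le C\big(\|T'\|_2+\|T\|_2\big).
\end{equation}
Now take $b=1$ in \eqref{e:master}, and multiply by $g$ on the left and $g^*$ on the right. By \eqref{e:rules},
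\begin{equation}\label{e:Tprime}
T'=-\sum_ja_j^w\kappa_jT+h\sum_j(B+TB)\kappa_jT+Y,
\end{equation}
where $Y$ is a finite sum of terms $BTB$ and $BTBTB$. Each $B$ here is holomorphic in $|z|<2\eta_0$, so $\partial_sB$ and $\kappa_jB$ are uniformly bounded for $|z|\le\eta_0$.

Insert \eqref{e:Tprime} into $\partial_sJ=2\real\tr(T^*T')$. Because $a_j^w$ is self-adjoint, \eqref{e:trkappa} gives
\[
-2\real\tr(T^*a_j^w\kappa_jT)=\tr\big(T^*(\kappa_ja_j^w)T\big),
\]
so no derivative of $T$ remains in the leading term. Hence
\[
\partial_sJ=\real\tr(T^*\tilde Y)+h\sum_j\real\tr(Y_j\kappa_jT),\qquad Y_j=T^*(B+TB),
\]
with $\tilde Y$ of the same form as $Y$. Differentiate once more in $s$. By \eqref{e:trkappa},
\[
\partial_s\tr(Y_j\kappa_jT)=\tr\big((\partial_sY_j)\kappa_jT\big)-\tr\big((\kappa_jY_j)T'\big).
\]
Using $\|T\|\le1$ and \eqref{e:kappaT}, we see that $\|\tilde Y\|_2\le C\|T\|_2$, and that $\partial_s\tilde Y$, $\partial_sY_j$ and $\kappa_jY_j$ have Hilbert--Schmidt norms at most $C(\|T'\|_2+\|T\|_2)$. Therefore
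\[
|\partial_s^2J|\le C\|T\|_2\big(\|T'\|_2+\|T\|_2\big)+Ch\big(\|T'\|_2+\|T\|_2\big)^2\le2\|T'\|_2^2+C\|T\|_2^2
\]
once $h$ is small. With \eqref{e:laplace} and \eqref{e:trace bounds}, this gives $2\|T'\|_2^2\le\partial_\eta^2J+CM$ for $|z|\le\eta_0$. For $0<\ep<\eta_0$,
\[
\int_\ep^{\eta_0}(\eta-\ep)\,\partial_\eta^2J(i\eta)\,d\eta=(\eta_0-\ep)\partial_\eta J(i\eta_0)-J(i\eta_0)+J(i\ep)\le CM,
\]
again by \eqref{e:trace bounds}. Now let $\ep\to0$.
\end{proof}

For a slow symbol $b$ that belongs to $C_0^\infty(\R^{2n})+S(\mu)$, put
\[
\E_b(z):=\tr(b^wR(z))-(2\pi h)^{-n}\int\frac{b}{\ell-z}\,dxd\xi .
\]
The second condition on $b$ serves only to make both terms finite. Our bounds involve only the seminorms of $b$ as a slow symbol.

\begin{lemma}\label{l:symbol}
For small $h$, we have $\displaystyle\int_0^\infty|\E_{1-\ell}(i\eta)|\,d\eta\le CM$.
\end{lemma}

\begin{proof}
We begin with a crude bound. Let $c:=b/(\ell-i\eta)$. This is a slow symbol, and each of its seminorms is at most $C\eta^{-1}$ times a power of $1+\eta^{-1}$. By \eqref{e:slow}, the operator
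\[
(L-i\eta)c^w-b^w=(L-\ell^w)c^w+\ell^wc^w-(\ell c)^w
\]
lies in $\Psi(\mu)$, with seminorms obeying bounds of the same kind. Multiplying by $R$ and taking the trace, we find $r_0=r_0(n)$ so that
\begin{equation}\label{e:crude}
|\E_b(i\eta)|\le CM\eta^{-2}(1+\eta^{-1})^{r_0},\qquad\eta>0 .
\end{equation}
This handles the range $\eta\ge\eta_0$.

For $\eta\le\eta_0$, we allow $b$ to depend holomorphically on $z$ in $|z|<2\eta_0$, and we claim that
\begin{equation}\label{e:recursion}
\partial_z\E_b=\E_{\tilde b}+O\big(\|T'\|_1+\|T'\|_2^2\big),\qquad\tilde b:=\partial_zb+\dive_\xi(ba)+be_z .
\end{equation}
Note that $\tilde b$ is a symbol of the same kind as $b$. By \eqref{e:unity} and an integration by parts in $\xi$,
\[
\partial_z\int\frac b{\ell-z}=\int\frac{\tilde b}{\ell-z}.
\]
On the operator side, \eqref{e:master} and \eqref{e:trkappa} give
\[
\partial_z\tr(b^wR)=\tr(\tilde b^wR)+h\sum_j\tr\big(E(\kappa_jR)R\big)+\tr(ER^2).
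\]
The last term is $\tr(BT')$. For the middle term we use
\[
2(\kappa_jR)R=\kappa_j(R^2)+R^2[L_j,L]R^2 ,
\]
which holds because $(\kappa_jR)R-R\kappa_jR=R[R,L_j]R$. Since $[L_j,L]\in\Psi(\mu)$, another application of \eqref{e:trkappa} turns the middle term into a sum of terms $\tr(BT')$ and $\tr(BT'BT')$. This proves \eqref{e:recursion}.

Put $I_r(b):=\int_0^{\eta_0}\eta^r|\E_b(i\eta)|d\eta$, for integers $r\ge0$. Integrate \eqref{e:recursion} from $i\eta$ to $i\eta_0$, and use \eqref{e:crude} at $\eta_0$. By Fubini's theorem, \eqref{e:trace bounds} and Lemma \ref{l:square},
\[
I_r(b)\le CM+I_{r+1}(\tilde b)+C\int_0^{\eta_0}\eta^{r+1}\big(\|T'\|_1+\|T'\|_2^2\big)d\eta\le CM+I_{r+1}(\tilde b).
\]
By \eqref{e:crude}, $I_{r_0+2}\le CM$ for every such symbol. After $r_0+2$ steps we obtain $I_0(1-\ell)\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:model}]
Throughout, $z=i\eta$. The operator $H-1$ is trace class, and $\int_0^\infty\real(t-i\eta)^{-1}d\eta=\frac\pi2\operatorname{sgn}t$ for real $t$. Hence
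\begin{equation}\label{e:count}
\int_0^\infty\real\tr\big((H-z)^{-1}-(1-z)^{-1}\big)d\eta=-\pi\tilde N,\qquad\tilde N:=N(H)+\tfrac12\dim\ker H .
\end{equation}

We first replace $H$ by $L$. Since $H-z=(1+ig^*gR)(L-z)$ is invertible, so is $1+iT$. As $\|T\|\le1$, the spectrum of $1+iT$ avoids $(-\infty,0]$. So $\Theta(z):=\tr\log(1+iT(z))$, with the principal branch, is holomorphic for $\imag z>0$ and tends to $0$ as $\eta\to\infty$. From $(H-z)^{-1}-R=-iRg^*(1+iT)^{-1}gR$ we get $\tr((H-z)^{-1}-R)=-\partial_z\Theta$. Thus
\[
\int_\ep^\infty\real\tr\big((H-z)^{-1}-R\big)d\eta=\imag\Theta(i\ep).
\]
Each eigenvalue $\tau$ of $T$ satisfies $|\arg(1+i\tau)-\real\tau|\le C|\tau|^2$. Lidskii's theorem and Weyl's inequality $\sum|\tau|^2\le\|T\|_2^2$ (see \cite{si}), together with \eqref{e:trace bounds}, give
\[
|\imag\Theta(i\ep)|\le|\tr T|+C\|T\|_2^2\le CM,\qquad0<\ep\le\eta_0 .
\]

Next we replace $L$ by $\ell$. We have $R-(1-z)^{-1}=(1-z)^{-1}((1-\ell)^w+E)R$, so
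\[
\tr\big(R-(1-z)^{-1}\big)=(2\pi h)^{-n}\int\Big(\frac1{\ell-z}-\frac1{1-z}\Big)dxd\xi+\frac{\E_{1-\ell}(z)+\tr(ER)}{1-z}.
\]
By \eqref{e:trace bounds} and $\|R\|\le1/\eta$, we have $|\tr(ER)|\le CM/(1+\eta)$. With Lemma \ref{l:symbol}, this shows that the last term has $L^1(d\eta)$ norm at most $CM$. Since $\int_0^\infty\real(\ell-z)^{-1}d\eta=\arctan(p/\mu)$, we conclude from \eqref{e:count} that
\[
\tilde N=(2\pi h)^{-n}\int\big(\one_{\{p<0\}}+f(p/\mu)\big)dxd\xi+O(M).
\]
Here $f(t):=\pi^{-1}\arctan(1/t)$ for $t\ne0$, and $f(0):=1/2$. Away from $0$, $f$ is odd and $|f(t)|\le\min(1,1/|t|)$.

We now check that $|\int f(p/\mu)d\xi|\le C\gamma(x)$. On $\supp(1-\chi)$ we have $|\ell|\ge c_0/4$, and hence $|f(p/\mu)|\le C\mu$. On $\supp\chi$ we have $\mu=\gamma(x)$ and $|\partial_\xi p|\ge c_0/4$. By the implicit function theorem, the pushforward of $\chi\,d\xi$ under $p(x,\cdot)$ has a density $\varrho$, whose Lipschitz constant and support are bounded uniformly in $x$. So
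\[
\Big|\int\chi f(p/\mu)\,d\xi\Big|\le\int_0^C\frac\gamma t\,|\varrho(t)-\varrho(-t)|\,dt\le C\gamma .
\]

This proves \eqref{e:model count} with $\tilde N$ in place of $N(H)$. The same estimate applies to $H+g^*g$. Since $g$ is injective, $N(H)$ lies between the values of $\tilde N$ for $H+g^*g$ and for $H$, and the proof is complete.
\end{proof}

\section{Uniformly elliptic operators}\label{s:acoustic}

We now prove Theorem \ref{t:acoustic}. With a view to Section \ref{s:schrodinger}, we include an extra potential $W$, which may be unbounded.

\begin{proposition}\label{p:frame}
Assume \eqref{e:ell} and let $\lambda>0$. Let $W\in L^1(\Omega)$ be real valued and extended by zero. Suppose that, for all cubes $Q$ of side $1/\lambda$ and all $u\in H^1(\R^n)$,
\begin{equation}\label{e:W}
\lambda^{n-2}\int_Q|W|\le\Lambda,\qquad\int W_-|u|^2\le\frac1{8\Lambda}\int\big(|\nabla u|^2+\lambda^2|u|^2\big).
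\end{equation}
Then the index of the form $\int_\Omega\big(A\nabla u\cdot\nabla\bar u+(W-\lambda^2\beta)|u|^2\big)$, on $\{u\in H^1_0(\Omega):W_+^{1/2}u\in L^2\}$, differs from $\W(\lambda)$ by at most
\begin{equation}\label{e:frame error}
C(n,\Lambda)\Big(\lambda^n\omega(1/\lambda)+\lambda^n|\Omega_{1/\lambda}|+\lambda^{n-2}\int|W|\Big).
\end{equation}
\end{proposition}

\begin{proof}
The statement is invariant under dilations, so we may suppose $\lambda=1/h$, for any $h\in(0,1]$ we like. Until the last paragraph, all constants depend only on $n$ and $\Lambda$. Write $\partial:=h\nabla$ and rename $h^2W$ as $W$. The form becomes
\[
q(u):=\int_\Omega\big(A\partial u\cdot\partial\bar u+(W-\beta)|u|^2\big).
\]
We will frame $q$ between two model operators.

\emph{Step 1: the model.} Extend the coefficients to $\R^n$ by $A_0:=\one_\Omega A$ and $\beta_0:=\one_\Omega\beta-\one_{\Omega^c}$. Let $A_1$, $\beta_1$ be their convolutions with a fixed nonnegative mollifier supported in the unit ball. Put
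\[
d(x):=|W(x)|+\one_{\Omega_h}(x)+\int_{|y|<2}\big(|A_0(x+y)-A_0(x)|+|\beta_0(x+y)-\beta_0(x)|\big)dy,
\]
\[
\tilde\gamma:=h^{-n}\,d*\langle\cdot\rangle^{-n-1},\qquad\gamma:=\tilde\gamma/(1+\tilde\gamma).
\]
Then \eqref{e:gamma} holds for $\tilde\gamma$, and hence for $\gamma$. If $|x-x'|<1$ and $\alpha\neq0$, then
\begin{equation}\label{e:mollify}
|A_1(x)-A_0(x')|+|\beta_1(x)-\beta_0(x')|\le Cd(x'),\qquad|\partial_x^\alpha A_1(x)|+|\partial_x^\alpha\beta_1(x)|\le C_\alpha\min(1,d(x')).
\end{equation}
Averaging in $x'$ shows that the derivatives of $A_1$ and $\beta_1$ are $O(\gamma)$.

Let $K^2:=8\Lambda(\Lambda+3)$. Choose smooth $\psi_1,\psi_2\ge0$ with $\psi_1^2+\psi_2^2=1$, with $\psi_1=1$ for $|\xi|\le K/2$, and with $\psi_1$ supported in $\{|\xi|<K\}$. Define
\[
p:=\psi_1(\xi)^2\big(A_1(x)\xi\cdot\xi-\beta_1(x)\big)+\psi_2(\xi)^2 .
\]
This symbol is slow, and $p-1$ has compact support.

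To check \eqref{e:nondeg}, suppose $\gamma(x)$ is small. By \eqref{e:mollify}, $(A_1,\beta_1)(x)$ is then close either to $(0,-1)$ or to a pair obeying \eqref{e:ell}. In the first case $p\ge1/2$. In the second case $p\ge1$ for $|\xi|\ge K/2$, while $\xi\cdot\partial_\xi p-2p=2\beta_1\ge\Lambda^{-1}$ for $|\xi|\le K/2$. So \eqref{e:nondeg} holds.

The volume of $\{\xi:p(x,\xi)<0\}$ is a bounded function of $(A_1,\beta_1)(x)$. It vanishes near $(0,-1)$, and it equals the volume of the ellipsoid $\{A_1\xi\cdot\xi<\beta_1\}$ near the pairs obeying \eqref{e:ell}. So \eqref{e:mollify}, with $x'=x$, gives
\begin{equation}\label{e:volume}
\big|(2\pi h)^{-n}\vol\{p<0\}-\W(1/h)\big|\le Ch^{-n}\int d .
\end{equation}

We need two more estimates. First, if $\psi\in C_0^\infty(\{|\xi|<K\})$, then
\begin{equation}\label{e:lowfreq}
\int d\,|\psi(hD)f|^2\le C_\psi\|gf\|^2 .
\end{equation}
Indeed, $\psi(hD)f=\psi(hD)\theta(hD)f$, and the convolution kernel of $\psi(hD)$ is at most $Ck_h$, where $k_h:=h^{-n}\langle\cdot/h\rangle^{-n-1}$. By Cauchy--Schwarz, the left side of \eqref{e:lowfreq} is at most $C\int(d*k_h)|\theta(hD)f|^2$. Now $d*k_h\le\tilde\gamma$. Also $d*k_h\le C$, because $d$ has bounded averages over cubes of side $h$, by \eqref{e:W}. So $d*k_h\le C\gamma$, as needed.

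Second, let $q_1(v):=\int_{\R^n}(A_1\partial v\cdot\partial\bar v-\beta_1|v|^2)$, and abbreviate $\psi_i(hD)$ to $\psi_i$. Every correction term in the composition formula contains a derivative of $A_1$ or $\beta_1$, so
\begin{equation}\label{e:pform}
\langle f,p^wf\rangle=q_1(\psi_1f)+\|\psi_2f\|^2+O(\|gf\|^2).
\end{equation}

\emph{Step 2: lower bound on the index.} Let $f\in L^2(\R^n)$, $v:=\psi_1f$, and $u:=\min(1,\dist(x,\Omega^c)/h)\,v$. Then $u$ lies in the form domain. Compare the integrands of $q(u)$ and $q_1(v)$ separately on $\Omega\setminus\Omega_h$, on $\Omega_h$, and on $\Omega^c$, where $\beta_0<0$. By \eqref{e:mollify}, \eqref{e:lowfreq} and \eqref{e:pform},
\[
q(u)\le q_1(v)+C\int d\,\big(|v|^2+|\partial v|^2\big)\le\langle f,p^wf\rangle+C\|gf\|^2 .
\]
So the index of $q$ is at least $N(p^w+Cg^*g)$.

\emph{Step 3: upper bound on the index.} Let $u$ be in the form domain, extended by zero. Write $u=u_1+u_2$, where $u_2:=\psi_2u$. Then \eqref{e:lowfreq} applies to $u_1$ and $\partial u_1$. Put $A_0^+:=A_0+\one_{\Omega^c}I$, and let $A_1^+$ be its mollification. Then \eqref{e:mollify} holds for these as well, since the jumps of $\one_{\Omega^c}$ are dominated by those of $\beta_0$. Let $q_0^+$ and $q_1^+$ be the forms on $H^1(\R^n)$ with coefficients $(A_0^+,\beta_0)$ and $(A_1^+,\beta_1)$.

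By \eqref{e:W} and \eqref{e:lowfreq},
\[
q(u)\ge q_0^+(u)-2\int W_-\big(|u_1|^2+|u_2|^2\big)\ge q_0^+(u)-\frac1{4\Lambda}\big(\|\partial u_2\|^2+\|u_2\|^2\big)-C\|gu\|^2 .
\]
Every term of $q_0^+(u)-q_0^+(u_2)$ contains $u_1$ or $\partial u_1$. The coefficients of $q_0^+-q_1^+$ are $O(\min(1,d))$. So Young's inequality and \eqref{e:lowfreq} give
\[
q_0^+(u)-q_0^+(u_2)\ge q_1^+(u)-q_1^+(u_2)-\frac1{4\Lambda}\|\partial u_2\|^2-\|u_2\|^2-C\|gu\|^2 .
\]
We also have $q_0^+(u_2)\ge\Lambda^{-1}\|\partial u_2\|^2-\Lambda\|u_2\|^2$, and $\|\partial u_2\|^2\ge2\Lambda(\Lambda+3)\|u_2\|^2$ by the choice of $K$. Combining these,
\[
q(u)\ge q_1^+(u)-q_1^+(\psi_2u)+\|\psi_2u\|^2-C\|gu\|^2 .
\]
Let $P_1$ be the differential operator with form $q_1^+$. Then
\[
P_1-\psi_1P_1\psi_1-\psi_2P_1\psi_2=\tfrac12\sum_{i=1}^2[\psi_i,[\psi_i,P_1]]\in\Psi(\mu),
\]
because $\nabla\psi_i$ has compact support and the derivatives of the coefficients are $O(\gamma)$. As $q_1^+\ge q_1$, it follows from \eqref{e:pform} that
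\[
q(u)\ge q_1(\psi_1u)+\|\psi_2u\|^2-C\|gu\|^2\ge\langle u,p^wu\rangle-C\|gu\|^2 .
\]
So the index of $q$ is at most $N(p^w-Cg^*g)$.

\emph{Step 4: conclusion.} Theorem \ref{t:model} applies to $p^w\pm Cg^*g$, with $h_0$ depending only on $n$ and $\Lambda$. Fix $h=h_0$. By \eqref{e:volume} and Steps 2 and 3, the index of $q$ differs from $\W(1/h)$ by at most $C\int d$. For $|y|<h$, translation by $y$ changes $(A_0,\beta_0)$ by at most $\omega(h)+C|\Omega_h|$ in $L^1(\R^n)$. A translation by $|y|<2$ is a composition of a bounded number of these. Hence $\int d\le C(\omega(h)+|\Omega_h|+\int|W|)$, which is \eqref{e:frame error}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:acoustic}]
Proposition \ref{p:frame} with $W=0$ is \eqref{e:acoustic est}. Suppose now that $A$ and $\beta$ have bounded variation and $\partial\Omega$ is Lipschitz. Then $\omega(r)=O(r)$ by \eqref{e:translate}, and $|\Omega_r|=O(r)$. This settles the Dirichlet case.

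Since $N_N\ge N_D$, it remains to bound $N_N$ from above. Let $r:=1/\lambda$ and $\vartheta:=\frac\pi2\min(1,\dist(x,\Omega^c)/r)$. Apply \eqref{e:ims} with $\chi_1=\sin\vartheta$ and $\chi_2=\cos\vartheta$. The localization error is at most $C\lambda^2\one_{\Omega_r}|u|^2$.

The function $\chi_1u$ lies in $H_0^1(\Omega)$, so it contributes at most the Dirichlet count for the coefficients $A$ and $\beta+C\one_{\Omega_r}$. By \eqref{e:acoustic est}, this is $\W(\lambda)+O(\lambda^{n-1})$.

The function $\chi_2u$ vanishes off $\Omega_r$. Given $\ep>0$, local charts let us cover $\Omega_r$, up to a null set, by $O_\ep(\lambda^{n-1})$ subsets of $\Omega$ that are uniformly bi-Lipschitz images of cubes of side $\ep r$, with overlap bounded independently of $\ep$. If $\chi_2u$ has mean zero on each of them, Poincar\'e's inequality gives $\lambda^2\|\chi_2u\|^2\le C\ep^2\|\nabla(\chi_2u)\|^2$. For small fixed $\ep$, the localized form is then nonnegative. So $\chi_2u$ contributes $O(\lambda^{n-1})$ to the index.
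\end{proof}

\section{Schr\"odinger operators}\label{s:schrodinger}

\begin{proof}[Proof of Theorem \ref{t:main}]
Replacing $V$ by $V/h^2$, we may take $h=1$. We may also assume $\V<\infty$. Put $\Lambda:=19+2^{n+1}$, and apply Proposition \ref{p:cubes} with a small $\delta\le1$, to be fixed below in terms of $n$. We will use Proposition \ref{p:frame} on each $G_j$, with $\lambda=2^j$ and $A=I$. Let
\[
\beta_j:=\min\big(16,\max(1,4^{-j}k^2)\big).
\]
This is a fixed Lipschitz function of $2^{-j(n-1)}\Phi_-$. By \eqref{e:translate}, its modulus $\omega$ on $G_j$ satisfies $2^{jn}\omega(2^{-j})\le C|\nabla\Phi_-|(G_j)$. Moreover, by \eqref{e:sigma},
\[
\Big|2^{jn}\int_{G_j}\beta_j^{n/2}-\int_{G_j}k^n\Big|\le\sigma_j .
\]
Put $\ep_j:=\sigma_j+|\nabla\Phi_-|(G_j)$. Since the $G_j$ are disjoint,
\begin{equation}\label{e:sum}
\int_{\R^n\setminus\bigcup G_j}k^n+\sum_j\ep_j\le C\V .
\end{equation}

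For the lower bound, observe that on $G_j$,
\[
V\le W-4^j\beta_j,\qquad W:=V_++4^j\one_{\{k<2^j\}}.
\]
By \eqref{e:clean}, this $W$ obeys \eqref{e:W}, and $2^{j(n-2)}\int_{G_j}W\le\sigma_j$. Proposition \ref{p:frame} therefore provides a subspace of $H_0^1(G_j)$, of dimension at least $c_n\int_{G_j}k^n-C\ep_j$, on which the form of $-\Delta+V$ is negative. Summing over $j$ and using \eqref{e:sum}, we get $N(1)\ge c_n\int k^n-C\V$.

For the upper bound, put
\[
\vartheta_j:=\tfrac\pi2\min\big(1,2^j\dist(x,G_j^c)\big),\qquad\chi_j:=\sin\vartheta_j,\qquad\chi_*:=\cos\sum_j\vartheta_j .
\]
Then $\chi_*^2+\sum\chi_j^2=1$. Let $\Gamma_j:=(G_j)_{2^{-j}}$. The localization error in \eqref{e:ims} is at most $Y|u|^2$, where $Y:=3\sum_j4^j\one_{\Gamma_j}$.

The function $\chi_*$ vanishes on each $G_j\setminus\Gamma_j$. By \eqref{e:clr}, \eqref{e:sigma} and \eqref{e:sum}, the contribution of $\chi_*u$ to the index is at most
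\[
C\int_{\{\chi_*\ne0\}}(k^2+Y)^{n/2}\le C\int_{\R^n\setminus\bigcup G_j}k^n+C\sum_j\sigma_j\le C\V .
\]

The function $\chi_ju$ lies in $H_0^1(G_j)$, and on $G_j$,
\[
V-Y\ge W-4^j\big(\beta_j+3\cdot\one_{\Gamma_j}\big),\qquad W:=-k^2\one_{\{k>2^{j+2}\}}.
\]
Since $2^{j(n-2)}|W|\le k^n\one_{\{k>2^{j+2}\}}$, the first condition in \eqref{e:W} follows from \eqref{e:clean}, and $2^{j(n-2)}\int_{G_j}|W|\le\sigma_j$. On each cube $Q$ of $G_j$, the inequalities of H\"older and Sobolev give
\[
\int_Q|W||u|^2\le C(n)\,\delta^{2/n}\int_Q\big(|\nabla u|^2+4^j|u|^2\big).
\]
We fix $\delta$ so that $C(n)\delta^{2/n}\le1/(8\Lambda)$, which yields the second condition in \eqref{e:W}. Adding $3\cdot\one_{\Gamma_j}$ to $\beta_j$ changes the Weyl term and the error \eqref{e:frame error} by at most $C\sigma_j$. So by Proposition \ref{p:frame}, $\chi_ju$ contributes at most $c_n\int_{G_j}k^n+C\ep_j$. Summing and using \eqref{e:sum}, we get $N(1)\le c_n\int k^n+C\V$.
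\end{proof}

\appendix

\section{Dyadic decomposition of a BV potential}\label{a:cubes}

\begin{proof}[Proof of Proposition \ref{p:cubes}]
Since $\Phi_-=k^{n-1}$, the coarea formula provides $t_j\in[2^j,2^{j+1})$ so that the sets $S_j:=\{k>t_j\}$ obey
\[
\sum_{j\in\Z}2^{j(n-1)}\Per(S_j)\le C\V .
\]
Each $S_j$ has finite measure, because $k\in L^n$. Call an open dyadic cube $Q$ of side $2^{-j}$ \emph{selected} if $|Q\cap S_j|>|Q|/2$. Let $F_j$ be the union of the selected cubes of side $2^{-j}$. Applying \eqref{e:poincare} in each cube, to the indicator of $S_j$ or of its complement, gives
\begin{equation}\label{e:symdiff}
\sum_j2^{jn}|S_j\,\triangle\,F_j|\le C\V .
\end{equation}

Say that two dyadic cubes are neighbors if they have the same size and share a face. Call a selected cube \emph{exposed} if it has a neighbor that is not selected. By \eqref{e:poincare}, $S_j$ has perimeter at least $c2^{-j(n-1)}$ in the box formed by such a pair. Hence there are at most $C\V$ exposed cubes, of all sizes together. Every nonempty $F_j$ is a finite union of cubes and so contains an exposed cube. Thus only finitely many cubes are selected.

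Call a selected cube a \emph{leaf} if it contains no smaller selected cube. The leaves are disjoint. Call a selected cube \emph{mixed} if it is not a leaf, but is not covered, up to a null set, by smaller selected cubes.

There are at most $C\V$ mixed cubes. Indeed, if $Q$ is mixed, the selected cubes of largest side strictly inside $Q$ do not fill $Q$, so one of them is exposed. That cube determines $Q$, as the smallest selected cube strictly containing it.

Likewise there are at most $C\V$ pairs $(Q,Q')$ in which $Q$ is a leaf and $Q'$ is a neighbor that is not a leaf. If $Q'$ is not selected, then $Q$ is exposed. The pairs with $Q'$ mixed are counted by the previous paragraph. In the remaining case $Q'$ is covered by smaller selected cubes, and one of these, $Q''$, has a face inside the common face of $Q$ and $Q'$. The neighbor of $Q''$ across that face lies strictly inside the leaf $Q$, so it is not selected. Hence $Q''$ is exposed. As the leaves are disjoint, $Q''$ and that face determine the pair $(Q,Q')$.

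Next, put $Z:=\bigcup_j\big(S_j\setminus(S_{j+1}\cup F_j)\big)$. By \eqref{e:symdiff}, $\int_Zk^n\le C\V$. Almost every $x\notin Z$ with $k(x)>0$ lies in $F_i\setminus S_{i+1}$ for some $i$. The smallest selected cube containing $x$ is then a leaf or is mixed. If its side is $2^{-j}$, then $j\ge i$, and so $k(x)\le2^{j+2}$. Two consequences follow. In a leaf of side $2^{-j}$, the set $\{k>2^{j+2}\}$ is contained in $Z$, up to a null set. And the integral of $k^n$ over the complement of the leaves is at most $C\V$, since each mixed cube accounts for at most $4^n$.

To estimate $V_+$, let $Q$ be a leaf of side $2^{-j}$. Then $Q\subseteq\mathcal U$, and $\Phi_+$ vanishes on more than half of $Q$. Considering separately the cases $V\le4^j$ and $V>4^j$, and using $n\ge3$, we find $2^{j(n-2)}V_+\le2^{jn}\one_{S_j^c}+2^j\Phi_+$. By \eqref{e:poincare},
\[
2^{j(n-2)}\int_QV_+\le2^{jn}|Q\setminus S_j|+C|\nabla\Phi_+|(Q).
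\]
The sum of the right side over all leaves is at most $C\V$.

Now discard the leaves that violate \eqref{e:clean}. By the last two paragraphs there are at most $C\V$ of them, and their total contribution to $\int k^n$ is at most $C\V$. Let $G_j$ be the interior of the union of the closures of the remaining leaves of side $2^{-j}$. The boundary of $G_j$ consists of faces of side $2^{-j}$, and our counts show that there are at most $C\V$ such faces for all $j$ together. This bounds the sum over $j$ of the first term in \eqref{e:sigma}. The second term is bounded by \eqref{e:symdiff}, the third by $\int_Zk^n$, and the fourth by the estimate for $V_+$.
\end{proof}

\section{A potential with a larger remainder}\label{a:example}

The following example is modeled on the disconnected fractal drums of \cite{la}. Let $n\ge3$, and for $i\ge1$ put $r_i:=2^{-i^2}$ and $m_i:=i!\,r_i^{1-n}$. Choose pairwise disjoint open cubes in a bounded set, $m_i$ of them of side $2r_i$. This is possible because the sides are powers of two and the total volume is finite. Let $S$ be the union of the concentric cubes of half the side, and put $V:=1-2\cdot\one_S$. Then \eqref{e:V} holds, and for $0<s<1$,
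\[
\|\one_S\|_{W^{s,1}}\le C_s\sum_im_ir_i^{n-s}=C_s\sum_ii!\,r_i^{1-s}<\infty .
\]

On each of the chosen cubes, $V$ has mean at least $3/4$. By Poincar\'e's inequality, there is $C_1$ so that $\int(h^2|\nabla u|^2+V|u|^2)\ge0$ over such a cube of side $2r_l$, whenever $h\ge C_1r_l$. Take $h=C_1r_i$ with $i$ large. Then the cubes with $l\ge i$ contribute nothing to the index. On the cubes of $S$ with $l<i$ we use Neumann bracketing, and elsewhere $V=1$. This gives
\[
N(h)\le\sum_{l<i}m_l\Big(c_n(r_l/h)^n+C(r_l/h)^{n-1}\Big).
\]
The Weyl term is $c_nh^{-n}\sum_lm_lr_l^n$. Consequently
\[
h^{n-1}\Big(c_nh^{-n}\int V_-^{n/2}-N(h)\Big)\ge\frac{c_n}{C_1}\,i!-C\sum_{l<i}l!\ \longrightarrow\ \infty\qquad\text{as }i\to\infty,
\]
and the remainder is not $O(h^{1-n})$.

\end{document}
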